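\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{claim}{Claim}
\newtheorem{quest}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}

\title[The longest shortest fence for every area]
{The longest shortest fence\\ for every prescribed area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the convex body isoperimetric conjecture in the plane: whatever
fraction of a convex set of given area has to be fenced off, the shortest
fence is longest for the disc, and for no other set. For the fraction $1/2$
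this is the theorem of Esposito, Ferone, Kawohl, Nitsch and Trombetti.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the cheapest way of dividing a planar convex set $K$
into two parts of prescribed, possibly different, areas. The cost of the
division is measured by the isoperimetric profile
\[
I_K(A)=\inf\{Per(G;K):\ G\subset K,\ |G|=A\},\qquad 0<A<|K|,
\]
where $|\cdot|$ is the area and $Per(G;K)$ is the perimeter of $G$ in the
interior of $K$. Let $K^\sharp$ be a disc of area $|K|$. Solving a problem of
P\'olya, Esposito, Ferone, Kawohl, Nitsch and Trombetti \cite{EFKNT} proved
that $I_K(|K|/2)\le I_{K^\sharp}(|K|/2)$, with equality only for discs. One
is led to ask whether the two parts need to be equal.

\begin{quest}\label{q}
Does $I_K(A)\le I_{K^\sharp}(A)$ hold for every convex $K$ and every $A$?
\end{quest}

The affirmative answer is known as the \emph{convex body isoperimetric
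conjecture} in the plane, and is attributed to Wichiramala (see
\cite{B,WW}). Berry et al.\ \cite{B} proved it for regular polygons and, for a
given $K$, when $A$ is small enough. Wang and Wang \cite{WW} proved it for
smooth sets with two orthogonal axes of symmetry and exactly four vertices,
and for perturbations of the disc. As far as we know, $1/2$ was the only
fraction for which it had been established for all convex sets. We answer
Question \ref{q} completely.

\begin{theorem}\label{main}
If $K\subset\R^2$ is a bounded open convex set and $0<A<|K|$, then
\[
I_K(A)\le I_{K^\sharp}(A).
\]
If equality holds for one value of $A$, then $K$ is a disc.
\end{theorem}

As a consequence, the disc maximizes every relative isoperimetric constant.
Given any function $\omega:(0,|K|)\to(0,\infty)$, put
\[
\gamma_\omega(K)=\inf_{G\subset K,\ 0<|G|<|K|}\frac{Per(G;K)}{\omega(|G|)}.
\]

\begin{corollary}\label{cor}
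For every bounded open convex $K\subset\R^2$ we have
$\gamma_\omega(K)\le\gamma_\omega(K^\sharp)$. If the infimum for $K^\sharp$ is
attained, equality holds only when $K$ is a disc.
\end{corollary}

As in \cite{EFKNT}, we study an extremal set. There the optimal arcs of that
set form a closed one-parameter family, which yields a formula for its area.
For unequal areas the two ends of an arc play different roles, and no such
family is available to us. We use a Lagrange multiplier rule instead, and test
it with a velocity made of the curvature and of the support function of an
inner parallel set. The idea of bounding the curvature at the ends of an
optimal arc through the second variation, while the boundary moves by
curvature, comes from the work of Hamilton \cite{H} and of Andrews and Bryan
\cite{AB} on curve shortening; see also Pankrashkin \cite{P}. We do not use
the theorem of \cite{EFKNT}, which thus receives a new proof.

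The plan is the following. In Section \ref{prel} we replace fences by
circumscribed wedges. In Section \ref{proof} we solve the resulting minimum
problem; the last step uses finitely many values of elementary functions,
listed in Table \ref{tab}. Section \ref{last} contains the proof of the
corollary and some remarks.

\section{Notation and preliminaries}\label{prel}

From now on we take closures, so that $K$ is a convex body. We write
$e(\varphi)=(\cos\varphi,\sin\varphi)$, $H(\varphi)$ for the support function
of $K$, and $S=H+H''$ for its length measure. Functions of the normal angle
$\varphi$ are also regarded as functions on the boundary. The disc of radius
$t$ centered at the origin is $B_t$, and $x_\pm=\max\{\pm x,0\}$. For a pair
$(\sigma,\beta)$ we always put
\[
\varphi_1=\sigma-\beta,\quad \varphi_2=\sigma+\beta,\quad
s=\sin\beta,\quad c=\cos\beta,\quad \alpha=\frac\pi2-\beta .
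\]
If $0<\beta<\pi/2$, the supporting lines with normals $e(\varphi_1)$,
$e(\varphi_2)$ bound a wedge of opening $2\alpha$ which contains $K$. Let $O$
be its vertex and let $N_K(\sigma,\beta)=|\mathrm{conv}(K\cup\{O\})|-|K|$. With
$\bar H=\frac12(H(\varphi_2)+H(\varphi_1))$ and
$\tilde H=\frac12(H(\varphi_2)-H(\varphi_1))$, the Gauss--Green formula gives
\begin{equation}\label{gap}
cN_K=\frac c2\int_{\varphi_1}^{\varphi_2}(H'^2-H^2)\,d\varphi
+s\bar H^2-\frac{c^2}{s}\tilde H^2 .
\end{equation}
We use \eqref{gap} to define $cN_K$ for all $\beta\in(0,\pi)$, and we extend
it continuously by $0$ at $\beta=0$.

\begin{lemma}\label{wedge}
Let $0<\beta<\pi/2$, and let $G$ be the intersection of $K$ with a disc
centered at $O$. Then $Per(G;K)^2\le4\alpha(|G|+N_K)$.
\end{lemma}

\begin{proof}
In polar coordinates about $O$, the ray of the wedge with angle $\theta$ meets
$K$ in an interval $[r_1(\theta),r_2(\theta)]$, and
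$N_K=\frac12\int r_1^2\,d\theta$. Let $t$ be the radius of the disc and
$\vartheta\le2\alpha$ the measure of $\{\theta:r_1<t<r_2\}$. Then
$Per(G;K)\le t\vartheta$ and $|G|+N_K\ge t^2\vartheta/2$.
\end{proof}

Fix $\tau\in(0,1/2]$ and set
\begin{equation}\label{F}
\begin{gathered}
W=|K|-\frac\pi4,\qquad m=\tau W,\\
F_K(\sigma,\beta)=cN_K+c\Big(m+\frac\beta4\Big)-1-\frac54s .
\end{gathered}
\end{equation}

\begin{definition}[Admissible set]
We call $K$ $\tau$-admissible if $F_K\ge0$ for all $\sigma$ and all
$\beta\in[0,\pi/2]$. A pair in this range with $F_K(\sigma,\beta)=0$ is then
called active.
\end{definition}

Since $F_K(\sigma,\beta)-F_K(\sigma+\pi,\pi-\beta)=c(2m-W)$, an admissible
set satisfies $F_K\ge0$ for all $\beta\in(0,\pi)$. The choice $\beta=\pi/2$
shows that its width is at least $3$. Moreover $m>1$: if the supporting line
with normal $e(\sigma)$ touches $K$ at a single point, then $N_K=o(\beta)$ and
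$F_K=m-1-\beta+o(\beta)$ as $\beta\to0$. Hence the active pairs form a compact
set on which $\beta>0$.

The circular segment with chord $2$ and half opening $\beta\in(0,\pi/2]$ has
radius $1/s$. Its area plus half the length of its arc is $m_0(\beta)$, and
the disc $D_\beta=B_{1/s+1/2}$ has area $W_0(\beta)+\pi/4$, where
\[
m_0(\beta)=\frac{1+s}{s^2}\,\beta-\cot\beta,\qquad
W_0(\beta)=\frac{1+s}{s^2}\,\pi .
\]
The function $m_0$ increases from $1$ to $\pi$, and $W_0$ decreases from
$\infty$ to $2\pi$. So there is exactly one $\beta_\tau\in(0,\pi/2]$ with
$m_0(\beta_\tau)=\tau W_0(\beta_\tau)$.

We recall the classical fact that the shortest fences of a disc are its
diameters and the circular arcs orthogonal to its boundary (see \cite{BS},
\cite[Section 4.1]{WW}).

\begin{proposition}\label{red}
Let $D=D_{\beta_\tau}$, and let $A\le|D|/2$ be the area cut from $D$ by an
orthogonal arc whose ends are seen from the center under the angle
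$2\beta_\tau$. If $|K|=|D|$ and $K$ is not $\tau$-admissible, then
$I_K(A)<I_D(A)$.
\end{proposition}

\begin{proof}
Put $\alpha_\tau=\pi/2-\beta_\tau$ and
$\Psi(\alpha)=\alpha(2+\cos\alpha)/\sin\alpha$, $\Psi(0)=3$. Then
$L:=I_D(A)=\Psi(\alpha_\tau)$ and $m=m_0(\beta_\tau)$. The function $\Psi$ is
increasing, because $(\Psi'\sin^2\alpha)'=2\sin\alpha\,(\alpha-\sin\alpha)$.
Define
\[
\Phi(\alpha)=\frac{4+5\cos\alpha}{\sin\alpha}+\alpha-\frac\pi2-4m+4A
-\frac{L^2}{\alpha},
\]
so that, for $K$ as well as for $D$,
\begin{equation}\label{Phi}
4(A+N)-\frac{L^2}{\alpha}=\frac{4F}{c}+\Phi(\alpha).
\end{equation}
We have $\Phi'=(L^2-\Psi^2)/\alpha^2$, hence $\Phi$ is largest at
$\alpha_\tau$. If $\alpha_\tau>0$, we apply \eqref{Phi} to $D$ with
$\beta=\beta_\tau$. The left-hand side vanishes, since $A+N_D$ is the area of
the sector with vertex $O$ bounded by the arc. Also $F_D=0$, since
$N_D=(1/s+1/2)^2(\tan\beta-\beta)$. Thus $\Phi(\alpha_\tau)=0$. If
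$\alpha_\tau=0$, then $L=3$, $m=\pi$, $A=9\pi/8$, and $\Phi(0+)=0$. In both
cases $\Phi\le0$.

By assumption and continuity, $F_K<0$ at some pair with $0<\beta<\pi/2$. There
$4\alpha(A+N_K)<L^2$, and Lemma \ref{wedge} applies with $|G|=A$.
\end{proof}

Let $\Omega$ be the set of angles at which the distribution function of $S$
has a finite derivative; it has full Lebesgue measure. We denote this
derivative by $\rho+1/2$, and we put $\rho=\infty$ outside $\Omega$.

\begin{lemma}\label{active}
Let $K$ be admissible, with $S\ge t\,d\varphi$ for some $t>0$, and let
$(\sigma,\beta)$ be active.
\begin{enumerate}[(a)]
\item For a suitable origin, $H(\varphi_i)=1/s+1/2$, the points
$x_i=H(\varphi_i)e(\varphi_i)$ lie on $\partial K$, and the sector of $K$ from
$x_1$ to $x_2$ has area $m+\cot\beta+\beta/4$.
\item $\rho(\varphi_i)\ge1/(2s)$ and
$1/\rho(\varphi_1)+1/\rho(\varphi_2)\le2s$.
\end{enumerate}
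\end{lemma}

\begin{proof}
As a function of $(\varphi_1,\varphi_2)$, $F_K$ has an interior minimum. Its
one-sided derivatives in $\varphi_i$ are the values at $H'(\varphi_i\pm)$ of a
polynomial of degree at most two. This polynomial therefore vanishes at some
$p_i\in[H'(\varphi_i-),H'(\varphi_i+)]$, and
$x_i=H(\varphi_i)e(\varphi_i)+p_ie'(\varphi_i)\in\partial K$. A change of
origin affects neither the one-sided derivatives nor the quadratic
coefficient $\pm c/2$, so the same points $x_i$ serve for every origin. We
choose the origin so that $\tilde H=0$ and $p_1=p_2=p$.

Note that $2s\bar H=(x_2-x_1)\cdot e'(\sigma)>0$. The stationarity condition
in $\sigma$ reads $2s\bar Hp=0$, so $p=0$. The one in $\beta$ then reads
\[
\frac12\int_{\varphi_1}^{\varphi_2}(H^2-H'^2)\,d\varphi
=m+\cot\beta+\frac\beta4 ,
\]
and the left-hand side is the area of the sector. Inserting this in $F_K=0$
we find $\bar H=1/s+1/2$, which proves (a).

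If $\varphi_i\in\Omega$, then
$H(\varphi_i+t_i)=\bar H+\frac12(\rho(\varphi_i)-1/s)t_i^2+o(t_i^2)$; otherwise
we take $t_i=0$ and omit the corresponding term below. The value of $F_K$ at
$(\varphi_1+t_1,\varphi_2+t_2)$ is
\[
\frac{\bar H}4\Big[2s\big(\rho(\varphi_1)t_1^2+\rho(\varphi_2)t_2^2\big)
-(t_1+t_2)^2\Big]+o(t_1^2+t_2^2).
\]
The bracket must be nonnegative. We get (b) by moving one angle at a time, and
then by taking $t_i$ proportional to $1/\rho(\varphi_i)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The whole section is devoted to the next statement.

\begin{theorem}\label{main1}
If $K$ is $\tau$-admissible and $|K|\le|D_{\beta_\tau}|$, then $K$ is a
translate of $D_{\beta_\tau}$.
\end{theorem}

To deduce Theorem \ref{main}, we may pass to complements and assume
$A\le|K|/2$. After a dilation, $K^\sharp$ and $A$ are as in Proposition
\ref{red} for a suitable $\tau$. If $K$ is not a disc, it is not admissible by
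Theorem \ref{main1}, and so $I_K(A)<I_{K^\sharp}(A)$.

\subsection{Reduction to a stationary set}

An admissible set has width at least $3$, hence diameter at most $2|K|/3$. As
$F_K$ is continuous in $K$, Blaschke's selection theorem provides an
admissible set of least area. It is enough to prove Theorem \ref{main1} for
such sets, for then any set satisfying its hypotheses has least area. From now
on $K$ has least area and $|K|\le|D_{\beta_\tau}|$.

\begin{proposition}\label{stat}
We have $S\ge t\,d\varphi$ for some $t>0$. For an active pair, let $S'$ be the
length measure of the arc of $\partial K$ from $x_1$ to $x_2$, and let
\[
\cL[V]=c\int V\,dS'-\Big(1+\frac s2\Big)\big(V(\varphi_1)+V(\varphi_2)\big).
\]
There are $\lambda>0$ and a finite measure $\mu\ge0$ on the active pairs such
that
\begin{equation}\label{EL}
\int\cL[V]\,d\mu+\lambda\int V\,dS=0
\end{equation}
for every bounded Borel function $V(\varphi)$. Finally,
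$\rho\ge1/(2\sin\bar\beta)$ everywhere, where $\bar\beta$ is the largest value
of $\beta$ among the active pairs.
\end{proposition}

\begin{proof}
For small $t$, let $K^t$ be the union of the discs of radius $t$ contained in
$K$, and let $H^t$ be its support function.

\begin{claim}
$K^t=K$ if $t$ is small; in particular $S\ge t\,d\varphi$.
\end{claim}

The function $cN_K+c\tau|K|$ has a positive minimum for $0\le\beta\le\pi/2$,
and $K^t\to K$ as $t\to0$. Hence there is $r_1$, independent of small $t$,
such that $\min F_{rK^t}>0$ for $r\ge r_1$. Take $t<1/r_1$, suppose that
$K^t\ne K$, and define $r_0>1$ by $|r_0K^t|=|K|$. We have
$\min F_{r_0K^t}\le0$, since otherwise a smaller dilate would be admissible.
So $rK^t$ is admissible and has an active pair for some $r\in[r_0,r_1]$.

The inner parallel body of $K$ at distance $t$ has support function $H^t-t$,
and its length measure is concentrated on $\{H^t=H\}$ (Aleksandrov's lemma on
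Wulff shapes, \cite[Section 7.5]{Sc}). On the open set $\{H^t<H\}$ the radius
of curvature of $rK^t$ is therefore $rt<1$. By Lemma \ref{active}(b),
$\varphi_1$ and $\varphi_2$ are not in this set. It follows that
$cN_{K^t}\ge cN_K$ at the active pair, while $cN_{K^t}>0$ because $K^t$ has no
corners. As $r>1$ and $|rK^t|\ge|K|$, we get $F_{rK^t}>F_K\ge0$ there, a
contradiction.

\begin{claim}
Identity \eqref{EL} holds with $\lambda>0$.
\end{claim}

For $V\in C^2$ and small $\varepsilon$, $H-\varepsilon V$ is a support
function. At $\varepsilon=0$ the area has derivative $-\int V\,dS$. The
function $F$ is a quadratic polynomial in $\varepsilon$ whose coefficients are
continuous in $(\sigma,\beta)$ for $\beta>0$. By \eqref{gap} and Lemma
\ref{active}(a), its derivative at an active pair is
$\cL[V]-\tau c\int V\,dS$. By minimality, this derivative cannot be positive
at all active pairs when $\int V\,dS>0$. The Hahn--Banach theorem gives
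$\mu\ge0$ and $\lambda'\ge0$, not both zero, for which \eqref{EL} holds with
$\lambda=\lambda'-\tau\int c\,d\mu$. Being an identity between finite
measures, \eqref{EL} extends to bounded Borel $V$. The choice $V=1$ shows that
$\mu\ne0$. The choice $V=H$, for which $\cL[H]=-2cN_K<0$, shows that
$\lambda>0$.

\smallskip
Lastly, let $V$ be the indicator of the open set of angles which are neither
$\varphi_1$ nor $\varphi_2$ for any active pair. Then $\cL[V]\ge0$, so this set
is $S$-null by \eqref{EL}, hence empty. Lemma \ref{active}(b) gives the bound
on $\rho$.
\end{proof}

Thus $K=C+B_{1/2}$, where $C$ has support function $h=H-1/2$ and a disc of
radius $1/(2\sin\bar\beta)\ge1/2$ rolls freely inside $C$. The curve
$\partial C$ is $C^{1,1}$; we denote by $P$ its length, by $dl$ its arclength,
and by $k=1/\rho$ its curvature. Then
\[
dS=(1+k/2)\,dl,\qquad W=|C|+P/2 .
\]
An active pair determines an arc $\Gamma\subset\partial C$ with ends
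$e(\varphi_i)/s$, the origin being that of Lemma \ref{active}. Its chord has
length $2$ and meets it at the angle $\beta$ at both ends. We call the region
between $\Gamma$ and its chord an \emph{active cap}. If $a$ is its area and
$\ell$ is the length of $\Gamma$, Lemma \ref{active} says that
\begin{equation}\label{cap}
a+\ell/2=m,\qquad k(\varphi_1)+k(\varphi_2)\le2s .
\end{equation}
Since $1<m\le m_0(\beta_\tau)$, we have $m=m_0(\beta_0)$ for some
$\beta_0\le\beta_\tau$, and $W\le W_0:=W_0(\beta_0)$. We shall compare the
active caps with the circular segment of angle $\beta_0$, using the notation
\begin{gather*}
s_0=\sin\beta_0,\qquad R=1/s_0,\qquad \ell_0=2R\beta_0,\qquad
q=2/\ell_0=s_0/\beta_0,\\
\delta=\beta-\beta_0,\qquad \ell=(1+\eta)\ell_0,\\
\cK=\int_{\partial C}(k-s_0)^2dl,\qquad \cK_\Gamma=\int_\Gamma(k-s_0)^2dl .
\end{gather*}
If $\cK=0$, then $K$ is a translate of $D_{\beta_0}$, and $m=\tau W$ forces
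$\beta_0=\beta_\tau$. So it remains to exclude $\cK>0$.

\subsection{Estimates for the inner set}

Put
\[
\varrho=\frac P{2\pi},\qquad \Delta=\pi\varrho^2-|C|,\qquad
R_*=\frac25(R^2+R+0.592).
\]

\begin{lemma}\label{per}
We have $|C|\ge\pi(\frac32\varrho-0.592)$ and
\begin{equation}\label{rho}
1\le\varrho\le\frac25\Big(\frac W\pi+0.592\Big)=R_*-\frac2{5\pi}(W_0-W).
\end{equation}
\end{lemma}

\begin{proof}
The width of $C$ is at least $2$, so $\varrho\ge1$. Write $C=C'+B_{1/2}$. The
body $C'$ has width at least $1$ and perimeter $P'=P-\pi$. If $r$ is its
inradius, we claim that $(\frac12-r)P'\le1/\sqrt3$. This is an inequality of
Scott (see \cite{SA}), whose proof we include. If $r<1/2$, then $C'$ lies in a
triangle $\mathcal T$ with the same incircle. Let $d$ be the longest side,
$y\ge1$ the altitude on it, and $\theta_1\le\theta_2$ the adjacent angles.
Since $\theta_1+2\theta_2\le\pi$, convexity gives
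$\tan\frac{\theta_1}2+\tan\frac{\theta_2}2\le2/\sqrt3$. Hence
\[
\Big(\frac12-r\Big)P'\le\frac{Per(\mathcal T)}2-2|\mathcal T|
=\frac y2\Big(\tan\frac{\theta_1}2+\tan\frac{\theta_2}2\Big)-d(y-1)
\le\frac1{\sqrt3}.
\]
Therefore $|C'|\ge rP'/2\ge P'/4-1/(2\sqrt3)$. The lemma follows from
$|C|=|C'|+P'/2+\pi/4$ and $W=|C|+\pi\varrho$.
\end{proof}

The next proof uses Hurwitz's method. With $4$ in place of $6$ the inequality
is known for general closed curves, see Nagasawa and Nakamura \cite{NN}.

\begin{lemma}\label{glob}
If $\beta_0\ge0.57$, then $\cK\ge6\Delta/\varrho^3$.
\end{lemma}

\begin{proof}
Here $\varrho\le R_*<2.36$, so that by Lemma \ref{per}
\[
u:=\frac\Delta{\pi\varrho^2}\le1-\frac{3}{2\varrho}+\frac{0.592}{\varrho^2}
<\frac{10}{21}.
\]
Let $x=l/\varrho$, write the normal angle as $x+\psi(x)$, and expand
$e^{i\psi}=\sum a_je^{ijx}$. Then $\sum|a_j|^2=1$, $\sum j|a_j|^2=0$, and
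$a_{-1}=0$ because the curve is closed. Moreover
$|C|=\pi\varrho^2\sum|a_j|^2/(j+1)$. The mean of $\psi'^2$ is
$Q=\sum j^2|a_j|^2$, and $\cK\ge\int(k-1/\varrho)^2dl=2\pi Q/\varrho$. We must
show that $Q\ge3u$, and we may assume $Q<10/7$. Now
\[
Q-3u=\Sigma_1-\frac32|a_1|^2,\qquad
\Sigma_1=\sum_{|j|\ge3}\frac{j(j^2-4)}{j+1}|a_j|^2 ,
\]
where the coefficient is $15/4$ for $j=3$ and at least $15/2$ otherwise. Put
$\Sigma_2=\sum_{j\ne0,1,2}|a_j|^2$. From $|e^{i\psi}|=1$ we get
$\sum a_{j+1}\bar a_j=0$, whence
\begin{align*}
|a_1|(|a_0|-|a_2|)&\le\sum_{j\ge2}\big(|a_ja_{j+1}|+|a_{-j}a_{-j-1}|\big)\\
&\le\Big(\frac23\Sigma_1\Big)^{1/2}\big(0.4|a_2|^2+0.2\Sigma_2\big)^{1/2}.
\end{align*}
On the other hand,
$|a_1|^2+3.8|a_2|^2+1.4\Sigma_2\le0.7\sum j(j+1)|a_j|^2=0.7Q<1$. Thus
$|a_0|^2>2.8|a_2|^2+0.4\Sigma_2$, which implies
$|a_0|-|a_2|>(0.4|a_2|^2+0.2\Sigma_2)^{1/2}$. We conclude that
$\frac32|a_1|^2\le\Sigma_1$.
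\end{proof}

\subsection{Estimates for the active caps}

Consider the increasing function
\[
m_1(\beta)=\frac{\beta-sc}{4s^2}+\frac{1-c+\beta}{2s}+\frac12 .
\]

\begin{lemma}\label{apriori}
We have $m_1(\bar\beta)\le m_0(\beta_0)$. Every active cap satisfies
$\beta\ge\beta_0/2$ and $0\le\eta\le1/4$. If $\beta_0\ge1.25$, then
$\eta\le1/8$.
\end{lemma}

\begin{proof}
For a cap with $\beta=\bar\beta$, the set $C$ contains the two discs of radius
$1/(2s)$ tangent to $\Gamma$ at its ends. The chord cuts from their convex hull
a cap of area $(\beta-sc)/(4s^2)+(1-c)/(2s)$ and arc length $1+\beta/s$. By
\eqref{cap}, $m\ge m_1(\bar\beta)$.

Now take any active cap. Circular segments maximize the area for given chord
and arc length, so \eqref{cap} implies $\eta\ge0$. Projecting $\Gamma$ on its
chord we get $c\ell\le2$. Hence $c\le q\le\cos(\beta_0/2)$, that is,
$\beta\ge\beta_0/2$.

The inner parallel arc of $\Gamma$ at distance $1/2$ is convex. With its own
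chord it bounds the area $m-\ell+f(\beta)\ge0$, where
$f(\beta)=c+(\beta-sc)/4$ and $-1/2\le f'\le0$. For the circular segment the
same computation gives
\[
m-\ell_0+f(\beta_0)=(R-\tfrac12)^2(\beta_0-s_0\cos\beta_0)
\le(1-s_0/2)^2\beta_0 .
\]
Subtracting, and using $f(\beta)-f(\beta_0)\le\beta_0/4$, we obtain
$\eta\le\frac{s_0}2(1-\frac{s_0}2)^2+\frac{s_0}8\le\frac14$.

Finally, write $W=\pi(r^2+r)$, where $3/4\le r\le R$ by \eqref{rho}. Replacing
the cap of $C$ by the circular segment does not change the sum of area and
half perimeter. The isoperimetric inequality then gives
$P-(\ell-\ell_0)\ge2\pi r$. By \eqref{rho},
\[
\frac{\ell-\ell_0}{2\pi}\le\frac25(r^2+r+0.592)-r\le R_*-R .
\]
For $\beta_0\ge1.25$ we have $R_*-R<0.05$ and $\ell_0>2.6$, so $\eta<1/8$.
\end{proof}

For a parameter $\kappa\ge0$ we set
\begin{gather*}
J=\frac12\cK_\Gamma-\kappa s_0\Big(1+\frac{s_0}2\Big)(\ell-\ell_0),\\
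g=\kappa\beta_0(\ell_0+\beta_0),\qquad
E=\frac{\pi^2-\beta^2}{3+\delta_-\beta_0}.
\end{gather*}

\begin{lemma}\label{loc}
Every active cap has the following properties.
\begin{enumerate}[(a)]
\item If $g+(\pi^2+1)\delta^2+2\delta_+\beta_0\le11$, then
$J\ge q(1+E)\delta^2$.
\item If $\beta_0\ge1.06$ and $\kappa\le1+R$, then $J\ge\delta^2$ and
$\cK_\Gamma\ge4.4\,\delta_+^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parametrize $\Gamma$ with constant speed by $z(x)\in\mathbb C$,
$x\in[-1,1]$, and write the normal angle as $\sigma+\beta x+\psi(x)$, where
$\psi(\pm1)=0$. Let $Q$ be the mean of $\psi'^2$. Then
\begin{equation}\label{JQ}
\frac Jq=\frac{Q+(\delta-\beta_0\eta)^2}{1+\eta}-g\eta .
\end{equation}
Expand $e^{i\psi}=\sum a_\xi e^{i\xi x}$ over $\xi\in\pi\mathbb Z$, so that
$\sum|a_\xi|^2=1$, $\sum\xi|a_\xi|^2=0$ and $\sum\xi^2|a_\xi|^2=Q$. Since
$ze^{-i\beta x}$ takes the same value at $x=\pm1$, we have
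$z=\frac\ell2e^{i\sigma}\sum a_\xi e^{i(\beta+\xi)x}/(\beta+\xi)$. The sector
spanned by $\Gamma$ thus has area
$a+\cot\beta=\frac{\ell^2}4\sum|a_\xi|^2/(\beta+\xi)$. For $\xi\ne0$,
\[
\frac\xi{\beta+\xi}=\frac{\xi(\xi-\beta)}{\xi^2-\beta^2}
\le\frac{\xi(\xi-\beta)}{\pi^2-\beta^2},
\]
and therefore
\begin{equation}\label{def}
\ell^2-4\beta(a+\cot\beta)\le\frac{\ell^2Q}{\pi^2-\beta^2}.
\end{equation}
By \eqref{cap}, $a=R^2\beta_0-\cot\beta_0-\ell_0\eta/2$. So the left-hand side
of \eqref{def} equals
\[
\ell_0^2\Big[(2+q\beta+\eta)\eta+\frac\delta{\beta_0}\Big(\frac1\chi-1\Big)\Big],
\qquad \chi=\frac{\delta\beta_0}{\beta}(\cot\delta+\cot\beta_0)>0,
\]
with $\chi=1$ if $\delta=0$. The function $1/x-\cot x-x/3$ is odd and
increasing on $(-\pi,\pi)$, and $\beta_0>-\delta$. This gives
$\delta(1-\delta\beta_0/3-\chi)\ge0$, so that the last term in the bracket is
at least $\delta^2/(3-\delta\beta_0)$. Using \eqref{def} in \eqref{JQ} we
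arrive at
\begin{equation}\label{J}
\frac Jq\ge\Big(\frac E{(1+\eta)^3}+\frac1{1+\eta}\Big)\delta^2
+(\Theta-g-2\delta_+\beta_0)\eta,
\end{equation}
where $\Theta=(\pi^2-\beta^2)(2+q\beta+\eta)/(1+\eta)^3$.

Since $q\ge2/\pi$, the product $(\pi^2-\beta^2)(2+q\beta)$ is at least $2\pi^2$
on $[0,\pi/2]$ and at least $9\pi^2/4$ on $[\pi/6,\pi/2]$; by concavity it is
enough to check the endpoints. As $\eta\le1/4$, we get
$\Theta\ge\pi^2(2+\frac34\eta)/(1+\eta)^3>11$. Also $3E\le\pi^2$, so the first
term on the right of \eqref{J} is at least
$(1+E)\delta^2-(\pi^2+1)\delta^2\eta$. This proves (a).

In case (b) we have $\beta\ge0.53>\pi/6$, hence
$\Theta\ge\frac34\pi^2(3+\eta)/(1+\eta)^3$. Moreover
$2\delta_+\beta_0\le\beta_0(\pi-2\beta_0)<1.09$, and
$g\le(\beta_0+\ell_0/2)(\beta_0+\ell_0)$, which increases with $\beta_0$. If
$\beta_0\le1.25$, then $g<10$ and $\Theta>12.3$. If $\beta_0\ge1.25$, then
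$g\le3\pi^2/2<14.81$ and, since $\eta\le1/8$, $\Theta>16.2$. So the last term
of \eqref{J} is nonnegative. From $\delta_-\beta_0\le\pi^2/8$ we get $E>1.74$,
and
\[
J\ge\frac2\pi\,(0.512\cdot1.74+0.8)\,\delta^2\ge\delta^2 .
\]
Finally, if $\delta>0$ then $\delta<0.511$, and (a) applies with $\kappa=0$. It
gives $\cK_\Gamma\ge\frac4\pi(1+\frac{\pi^2}4)\delta^2\ge4.4\,\delta^2$.
\end{proof}

\subsection{Choice of the variation}

The following proposition contradicts \eqref{EL} when $\cK>0$, and so
completes the proof of Theorem \ref{main1}.

\begin{proposition}
If $\cK>0$, there is $\kappa\ge0$ such that
\[
V=k-s_0+(\kappa-1)s_0^2\,(h-R)
\]
satisfies $\int V\,dS>0$, and $\cL[V]\ge0$ at every active pair.
\end{proposition}

\begin{proof}
On $\partial C$ the functions $k$, $h$, $hk$ have integrals $2\pi$, $2|C|$,
$P$. Since $W_0-W=\Delta-\pi(\varrho-R)(\varrho+R+1)$, we obtain
\begin{equation}\label{G}
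\int V\,dS=\frac12\cK-\kappa s_0^2\Delta+\kappa\pi s_0^2(\varrho-R)^2
+(2-\kappa)s_0^2(W_0-W).
\end{equation}
The operator $\cL$ vanishes on $\cos\varphi$ and $\sin\varphi$, so we may
compute $\cL[h]$ with the origin of Lemma \ref{active}. Then
$h(\varphi_i)=1/s$, and on $\Gamma$ the functions $k$, $h$, $hk$ have
integrals $2\beta$, $2(a+\cot\beta)$, $\ell$. Put
\[
v=1-\cos\delta,\qquad
T=s-s_0-c\delta=sv-c(\delta-\sin\delta)
=\int_{\beta_0}^\beta(x-\beta_0)\sin x\,dx .
\]
From \eqref{cap} we find
\begin{align*}
\cL[k-s_0]&\ge\frac c2\cK_\Gamma-cs_0\Big(1+\frac{s_0}2\Big)(\ell-\ell_0)
-(2+s_0)T-(s-s_0)^2,\\
s_0^2\,\cL[h-R]&=-cs_0\Big(1+\frac{s_0}2\Big)(\ell-\ell_0)+s_0(2v+T).
\end{align*}
Consequently
\begin{equation}\label{L}
\cL[V]\ge cJ-\Lambda,\qquad \Lambda=\Lambda_0+(2-\kappa)s_0(2v+T),
\end{equation}
where $\Lambda_0=2(s-s_0)v-2c(\delta-\sin\delta)+(s-s_0)^2$.

If $\delta=-d\le0$, then $cd/2\le s_0-s\le cd$. The first two terms of
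$\Lambda_0$ add up to at most $c(d+d\cos d-2\sin d)\le0$, and
$0\le T\le s_0d^2/2$. Thus
\begin{equation}\label{neg}
\Lambda\le\big[c^2+(2-\kappa)_+\,s_0(1+s_0/2)\big]\delta^2
\qquad(\delta\le0).
\end{equation}
If $\delta>0$, we insert $s-s_0=c\sin\delta+sv$ in $\Lambda_0$. We have
$v\sin\delta-\delta+\sin\delta\le\delta^3/3$, as the left-hand side has
derivative $2v\cos\delta$. This yields
\begin{equation}\label{pos}
\Lambda_0\le c\delta^2\big[c+(s+\tfrac23)\delta\big]+s(2+s)v^2
\qquad(\delta>0).
\end{equation}
We also note that $\kappa_*(\beta_0):=3R^2/R_*^3$ is decreasing in $R\ge1$,
hence increasing in $\beta_0$. By Lemma \ref{glob},
\begin{equation}\label{spare}
\frac12\cK-\kappa s_0^2\Delta>\frac12\Big(1-\frac{\varrho^3}{R_*^3}\Big)\cK\ge0
\quad\text{if }\beta_0\ge0.57,\ \kappa<\kappa_*(\beta_0).
\end{equation}

\medskip
\noindent\emph{Case (i): $\beta_0\ge1.06$.}
Let $\bar\delta=(\bar\beta-\beta_0)_+$ and $\bar v=1-\cos\bar\delta\le1-s_0$.
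We choose $\kappa=2+R\bar v$. Then
\[
\kappa\le1+R<2.15<2.16<\kappa_*(1.06).
\]
Since $1\le\varrho\le R_*<1.221$, we have
$1-\varrho^3/R_*^3\ge2(R_*-\varrho)$. By Lemma \ref{loc}(b),
$\cK\ge4.4\,\bar\delta^2\ge8.8\,\bar v$. Now \eqref{G}, \eqref{spare} and
\eqref{rho} give
\[
\int V\,dS>(R_*-\varrho)\Big(\cK-\frac{5\pi}2\bar v\Big)\ge0 .
\]
For $\delta\le0$, \eqref{neg} gives $\Lambda\le c\delta^2$. For $\delta>0$ we
have $v\le\bar v$ and $c\le\pi/2-\beta$, so by \eqref{pos}
\begin{align*}
\Lambda&\le c\delta^2\Big(c+\frac53\delta\Big)+(2+s)v(sv-\bar v)
+\bar v\,c\,(\delta-\sin\delta)\\
&\le\frac{11}6\Big(\frac\pi2-\beta_0\Big)c\delta^2\le c\delta^2 .
\end{align*}
In both cases $\cL[V]\ge0$ by \eqref{L} and Lemma \ref{loc}(b).

\medskip
\noindent\emph{Case (ii): $\beta_0<1.06$.}
We take $\kappa$ and $b$ from the row of Table \ref{tab} with
$b_1\le\beta_0<b_2$. In that table, with $d=b-b_1$,
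\begin{align*}
X&=\cos b+\Big(\sin b+\frac23\Big)d
+\frac{(2+\sin b)\big(d^2\sin b+2(2-\kappa)\sin b_2\big)}{4\cos b},\\
Y&=\frac{\sin b_2}{b_2}\Big(1+\frac{\pi^2-b^2}3\Big).
\end{align*}

\begin{table}[ht]
\centering\small
\begin{tabular}{cc|cc|c|cc|cc}
$b_1$&$b_2$&$\kappa$&$b$&$\kappa_*(b_1)$&$m_0(b_2)$&$m_1(b)$&$X$&$Y$\\ \hline
0   &0.45&0   &0.70&--   &1.343&1.351&3.459&3.989\\
0.45&0.57&0   &0.86&--   &1.454&1.456&3.652&3.828\\
0.57&0.68&0.79&1.01&0.792&1.565&1.568&3.453&3.652\\
0.68&0.76&1.13&1.12&1.134&1.652&1.660&3.410&3.510\\
0.76&0.82&1.38&1.19&1.381&1.722&1.724&3.182&3.404\\
0.82&0.88&1.55&1.27&1.560&1.796&1.804&3.238&3.286\\
0.88&0.94&1.72&1.34&1.730&1.875&1.879&3.122&3.171\\
0.94&1.00&1.88&1.41&1.889&1.959&1.961&2.896&3.052\\
1.00&1.06&2   &1.48&2.034&2.048&2.050&2.784&2.930
\end{tabular}
\medskip
\caption{The first four columns are exact; the others are rounded to three
decimals.}\label{tab}
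\end{table}

In each row $\kappa\le2$, and either $\kappa=0$, or $b_1\ge0.57$ and
$\kappa<\kappa_*(b_1)$. Hence $\int V\,dS>0$ by \eqref{G} and \eqref{spare}.

In each row $m_0(b_2)<m_1(b)$, so Lemma \ref{apriori} gives
$\beta_0/2\le\beta<b$ for all active caps. The hypothesis of Lemma
\ref{loc}(a) follows. Indeed, in the first row $g=0$, $\beta_0<0.45$ and
$|\delta|\le0.7$. In the others $g<7.41$ and $-0.53\le\delta\le0.48$, so that
$(\pi^2+1)\delta^2+2\delta_+\beta_0<3.53$.

If $\delta\le0$, then $q>0.82$ and $E>2.45$, whence $J\ge2.8\,\delta^2$. By
\eqref{neg},
\[
\Lambda\le\Big[1+(2-\kappa)\Big(1+\frac{\sin b_2}2\Big)\tan b_2\Big]c\delta^2 .
\]
The bracket is largest in the second row, where it is less than $2.63$. So
$\cL[V]\ge0$.

If $\delta>0$, then $J\ge Y\delta^2$. From \eqref{pos}, $T\le sv$ and
$v\le\delta^2/2$ we get
\[
\frac\Lambda{c\delta^2}\le c+\Big(s+\frac23\Big)\delta
+\frac{(2+s)\big(s\delta^2+2(2-\kappa)s_0\big)}{4c}.
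\]
For fixed $\beta_0$ the right-hand side increases with $\beta$, because
$c+s\delta$ has derivative $c\delta$. It is therefore at most $X$. Since $X<Y$
in each row, $\cL[V]\ge0$ again.
\end{proof}

\section{Corollaries and remarks}\label{last}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $\gamma_\omega(K)=\inf_AI_K(A)/\omega(A)$, so the inequality follows
from Theorem \ref{main}. If the infimum for $K^\sharp$ is attained at the area
$A$ and $K$ is not a disc, then
$\gamma_\omega(K)\le I_K(A)/\omega(A)<\gamma_\omega(K^\sharp)$.
\end{proof}

\begin{remark}
The weights $\min\{A,|K|-A\}^p$, $p\ge1/2$, and $(A(|K|-A))^{1/2}$ give back
the relative isoperimetric and Poincar\'e--Sobolev inequalities of
\cite{EFKNT}. For these weights a diameter is optimal in the disc. Corollary
\ref{cor} needs no such property.
\end{remark}

\begin{remark}
The proof also describes a good fence. If $K$ is not a disc and $A\le|K|/2$,
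then by Lemma \ref{wedge} and Proposition \ref{red} some circle, centered
outside the interior of $K$, cuts off the area $A$ and has length less than
$I_{K^\sharp}(A)$ inside $K$.
\end{remark}

\begin{remark}
The conjecture is stated in \cite{B} in every dimension. Our arguments are
planar, and we make no claim in higher dimensions.
\end{remark}

\end{document}
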